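# Tight Bounds for the Distributed Local Lemma with Bounded Arity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic distributed algorithm that solves the Lovász Local Lemma for constraints of bounded arity, under the criterion $pd^{1+\varepsilon}\le 1$, in $O(\log_d n)$ rounds. We also give a randomized algorithm that takes $O(1+\log_d\log n)$ rounds. These bounds hold whenever the dependency degree $d$ is at least some fixed iterated logarithm of $n$. For $\varepsilon<1$ they match, in both $n$ and $d$, the lower bounds of Brandt et al. [STOC'16] and of Chang, Kopelowitz and Pettie [FOCS'16]. For smaller $d$, down to a large constant, we lose a factor of at most $\log^* n$. The deterministic bound is a special case of a theorem that allows any arity, and it uses no network decomposition.

## 1 Introduction and Related Work

This paper determines the distributed complexity of the Lovász Local Lemma (LLL) for constraints of bounded arity, for all but extremely small degrees. We first fix the model and the problem.

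**The LOCAL model [Lin92].** The network is a graph $G=(V,E)$ with at most $n$ nodes and maximum degree at most $\Delta\ge2$. Nodes have distinct identifiers in $[N]$, and we identify each node with its identifier. In every synchronous round a node may send an arbitrary message to each neighbor. Local computation is free. Logarithms have base 2, except $\ln$.

**Instances.** Each node owns a variable that is uniform on $[q]$, where $q\ge 2$. Each nonempty clique $S$ of $G$ has a possibly empty set $\mathcal B_S\subseteq[q]^S$ of *forbidden assignments*, known to the nodes of $S$. Write $p_S=|\mathcal B_S|/q^{|S|}$. The task is to choose values that avoid all forbidden assignments. The *arity* is the largest $|S|$ with $\mathcal B_S\neq\emptyset$. The instance has *slack* $\lambda\ge1$ if

$$\sum_{S\ni v}p_S\,\lambda^{|S|}\le 1\qquad\text{for every node }v. \tag{1}$$

The nodes know $n,N,q,\Delta$ and $\lambda$. Slack 2 already guarantees that a solution exists, by a standard counting argument (cf. [WW22]).

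### 1.1 Background and State of the Art

**From $\Delta$-coloring to the LLL.** Ghaffari, Hirvonen, Kuhn and Maus [GHKM18] studied $\Delta$-coloring as a model problem that greedy methods cannot solve. They asked whether its complexity meets the known lower bounds. For constant degree, Bourreau, Brandt and Nolin [BBN26] have since shown that it does.

Those lower bounds come from sinkless orientation, which is an instance of the LLL. On $d$-regular graphs it needs $\Omega(\log_d n)$ deterministic rounds and $\Omega(\log_d\log n)$ randomized rounds [BFH+16, CKP16]. The general form of the question is therefore whether the LLL itself can be solved this fast. Chang and Pettie [CP19] conjectured that it can for constant degree, under a polynomial criterion.

**State of the art for the distributed LLL.** Let $p$ bound the probabilities of the bad events, and let $d$ bound the dependency degree.

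- Chung, Pettie and Su [CPS17] gave a randomized $O(\log_{1/epd^2}n)$-round algorithm for $epd^2<1$.
- Randomized $\operatorname{poly}(\log\log n)$-round algorithms are known for constant degree [FG17, RG20]. Flin et al. [FGH+26] recently extended this to every degree, for $pd^{1000}<1$.
- The general deterministic algorithms go through network decomposition [GHK18, RG20, GG24]. A decomposition takes $\widetilde O(\log^2 n)$ rounds, and the resulting bound under the classical criterion is $\widetilde O(\log^3 n)$ (see [FHJM26, Theorem 3]).
- Logarithmic deterministic bounds are known for special instances, such as tree-structured ones [CHL+20] and hypergraph sinkless orientation [BMN+25].

### 1.2 Our Results

Our first result is stated in the usual form, where the events are the nodes and communication runs on the dependency graph.

**Theorem 1.** *Fix $k\ge2$ and $\varepsilon>0$, and let $d_0$ be a sufficiently large constant. Consider LLL instances with $n$ events, each depending on at most $k$ variables, with $d_0\le d\le n$ and $pd^{1+\varepsilon}\le1$. Assume that identifiers and domain sizes are at most $2^{\operatorname{poly}(n)}$. Put $\ell=1+\log^*n-\log^*d$. These instances can be solved*

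- *deterministically in $O(\ell\cdot\log_d n)$ rounds, and*
- *with high probability in $O(\ell\cdot(1+\log_d\log n))$ rounds.*

*For $\varepsilon<1$ they require $\Omega(\log_d n)$ and $\Omega(\log_d\log n)$ rounds, respectively.*

If $d\ge\log^{(j)}n$ for any fixed $j$, then $\ell=O(1)$ and the bounds are tight. For $d=n^{\Omega(1)}$ the deterministic algorithm takes a constant number of rounds.

Theorem 1 follows from two results about condition (1). In these, and in Sections 2 to 5,

$$\ell=1+\max\{0,\ \log^*(Nq)-\log^*(\Delta\lambda)\}.$$

**Theorem 2 (Deterministic LLL).** *There is an absolute constant $C$ such that every instance with slack $\lambda\ge C\log\Delta$, of any arity, can be solved deterministically in*

$$O\Big(\ell\cdot\Big(1+\frac{\log n}{\log(\lambda/\log\Delta)}\Big)\Big)\ \text{rounds.}$$

**Theorem 3 (Randomized LLL).** *For each $k\ge2$ there is a constant $C_k$ such that every instance with arity at most $k$ and slack $\lambda\ge C_k(\log\Delta)^{2k}$ can be solved with high probability in*

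$$O\Big(\ell\cdot\Big(1+\frac{\log\Delta+\log\log n}{\log\lambda}\Big)\Big)\ \text{rounds.}$$

Here are three consequences of Theorem 2.

**Corollary 4.** *Fix $\varepsilon>0$. Assume that identifiers and domain sizes are at most $2^{\operatorname{poly}(n)}$, and that $\Delta$ and $d$ are at least a large constant. The following hold deterministically.*

1. *Suppose each node has $q\ge D\Delta^{\varepsilon}$ colors, and each color conflicts with at most $D\ge1$ colors of neighbors in total. Then a conflict-free choice takes $O((1+\log^*n-\log^*\Delta)\log_\Delta n)$ rounds. This includes independent transversals, and list and correspondence coloring with $\Delta^{1+\varepsilon}$ colors.*
2. *For $2\le c\le\Delta$, a $c$-coloring with defect $O((\Delta/c)\log\Delta)$ takes $O(\log n\log^*n)$ rounds.*
3. *Every LLL instance with $p\le d^{-\varepsilon d}$, of any arity, takes $O(\log n/\log\log n)$ rounds. Here the bound on domain sizes refers to the joint domain of the variables of an event.*

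**What is not proved.** We do not settle the Chang–Pettie conjecture. Our criterion charges a factor of order $\log\Delta$ for each variable of an event, so it excludes, for example, Boolean clauses. For constant degree a factor $\log^*n$ also remains. We give no new bound for $\Delta$-coloring itself.

### 1.3 Our Methods

A fixed table assigns to every identifier a very long list of random-looking values. In $O(\ell)$ stages, each node cuts its list into blocks and keeps one block. The list length drops roughly to its logarithm in each stage, until one value is left.

The difficulty is that all nodes choose at the same time. We do not partition the graph to coordinate them. Instead we use a *fractional cover* by overlapping pieces of radius $O(\log n/\log(\lambda/\log\Delta))$, which can be computed without breaking symmetry. Every piece charges its nodes for the blocks it objects to. A node averages these charges over the pieces containing it and keeps its cheapest block.

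The structural work is to show that suitable charges exist. They must cover every bad combination of choices while costing *each* node little. We obtain them by minimax arguments, provided that the current lists look random on every connected subset of the piece. Each stage passes this property on to the shorter lists.

Several ingredients have precedents.

- Fixing random strings per identifier is from [Lin92, CKP16]. Shrinking lists over $\log^*$ many stages is in the spirit of [Lin92, FHK16].
- Exponentially decaying weights appear in [LS93, MPX13]. Kuhn, Moscibroda and Wattenhofer [KMW06] average local solutions over a distribution of clusters to solve linear programs.
- Overlapping regions replace symmetry breaking in [BMN+25].
- Lemma 8 uses Baker's shifting technique [Bak94].
- Section 5 combines a codegree reduction as in hypergraph coloring [CM16], a moment bound of Kim–Vu type [KV00], and shattering [Bec91, BEPS16].

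### 1.4 Outline

Section 2 proves the structural results, which involve no communication. Section 3 constructs the cover. Sections 4 and 5 give the deterministic and the randomized algorithm. Section 6 derives Theorem 1 and Corollary 4, and Section 7 concludes.

## 2 Tests, Prices and Structural Results

Throughout, a node set is *connected* if it is nonempty and induces a connected subgraph. We use the standard fact that a node lies in at most $(e\Delta)^s$ connected sets of size $s$.

### 2.1 Tables and Tests

A *table* $X\in(\Omega^M)^V$ gives each node a list of $M$ symbols from a finite alphabet $\Omega$. A *cell* is a pair $(v,i)\in V\times[M]$. A *pattern* $\tau$ on a set $U$ consists of one cell of each node of $U$. We write $X_\tau\in\Omega^U$ for the contents of these cells.

**Definition 5 (Test).** A *$b$-test* $T$ over $\Omega$ assigns to every instance and every connected set $U$ a set $T(U)\subseteq\Omega^U$ of density at most $e^{-b|U|}$. The set $T(U)$ may depend only on $G[U]$ and on the forbidden assignments that involve nodes of $U$. A set $P$ is *$T$-clean* under $x\in\Omega^V$ if $x_U\notin T(U)$ for all connected $U\subseteq P$.

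### 2.2 Clean Sets Have Cheap Prices

Call a pattern $\tau$ on a clique $S$ *violated* if $X_\tau\in\mathcal B_S$.

**Lemma 6 (Pricing Lemma).** *Let $K\ge1$ and $b>0$, let $M$ be a positive integer, and suppose $\lambda\ge eKM$. Put $B=M/K+b+\ln(\Delta+1)+1$. There is a $b$-test $T$ over $[q]^M$ with the following property. If the instance has slack $\lambda$ and $P$ is $T$-clean under $X$, then there are prices $\pi:P\times[M]\to\mathbb R_{\ge0}$ such that*

1. *$\sum_i\pi(v,i)\le B$ for every $v\in P$, and*
2. *$\sum_{c\in\tau}\pi(c)\ge|\tau|$ for every violated pattern $\tau$ inside $P$.*

*Proof.* **A revealing process.** Take an ordered list $v_1,\dots,v_m$ of distinct nodes. Reveal the cells of $v_1$ one at a time, then those of $v_2$, and so on. Regard all unrevealed cells, including those of nodes outside the list, as independent and uniform. Each pattern $\tau$ on a clique of $G$ has the current weight

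$$\omega(\tau)=\Big(\frac{\lambda}{M}\Big)^{|\tau|}\cdot\Pr[\tau\text{ is violated}\mid\text{revealed cells}]\cdot\prod_{c\in\tau\text{ revealed}}\frac1{K+r_c}.$$

The number $r_c$ is fixed when $c$ is revealed. It is the factor by which $\sum_{\tau\ni c}\omega(\tau)$ changes when the conditional probabilities are updated, before the new factor $1/(K+r_c)$ is applied. If this sum is zero, put $r_c=1$. For a uniformly random table, $r_c$ has conditional expectation 1 given the earlier cells. Set

$$\pi_0(c)=\ln(1+r_c/K).$$

Revealing $c$ multiplies the total weight of the patterns through $c$ by $r_c/(K+r_c)\le1$ and changes no other weight. Under (1), the patterns meeting $\{v_1,\dots,v_j\}$ initially have total weight at most $j$. They therefore still have total weight at most $j$ once these $j$ nodes are processed.

The value $r_{(v,i)}$ is determined by the forbidden assignments at $v$, the content of $(v,i)$, and the contents and $r$-values of the cells of earlier neighbors of $v$. So it depends on the order only through the induced acyclic orientation. It also depends only on the component of $v$ in the graph induced by the nodes up to and including $v$.

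**The test.** Put $X_U\in T(U)$ if, for some ordering of $U$, the process gives $\sum_c\pi_0(c)>(B-1)|U|$. For a fixed ordering,

$$\mathbb E\,e^{\sum_c\pi_0(c)}=(1+1/K)^{M|U|}\le e^{M|U|/K}.$$

Two orientations with the same out-degrees differ on a union of directed cycles. Hence $G[U]$ has at most $(\Delta+1)^{|U|}$ acyclic orientations. By Markov's inequality and a union bound, $T(U)$ has density at most $e^{-b|U|}$.

**Prices for one ordering.** Let $P$ be clean, and run the process on any ordering of $P$. Apply cleanliness to each component of the graph induced by the first $j$ nodes. This shows that the cells of these nodes have total $\pi_0$-price at most $(B-1)j$.

A violated pattern $\tau$ inside $P$ has final weight

$$\omega(\tau)=\Big(\frac\lambda{KM}\Big)^{|\tau|}e^{-\pi_0(\tau)}\ \ge\ e^{|\tau|-\pi_0(\tau)}\ \ge\ |\tau|-\pi_0(\tau),$$

where $\pi_0(\tau)=\sum_{c\in\tau}\pi_0(c)$. For each such $\tau$, add $\omega(\tau)$ to the price of its last cell. The resulting prices satisfy property 2.

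The weight of a pattern does not change after its last cell is revealed. So the surcharges on the first $j$ nodes total at most $j$. The first $j$ nodes therefore pay at most $Bj$ in total, for every $j$.

**Balancing.** Given $y\in\mathbb R_{\ge0}^P$, order $P$ by decreasing $y$. Summation by parts shows that the prices for this ordering satisfy $\sum_v y_v\sum_i\pi(v,i)\le B\sum_vy_v$. By the minimax theorem, some convex combination of the price vectors of the orderings satisfies property 1. Convex combinations preserve property 2. ∎

### 2.3 Lifting a Test to Longer Lists

Let $T$ be a test over $\Omega$ and let $X\in(\Omega^M)^V$. A *conflict* is a pattern $\tau$ on a connected set $U$ with $X_\tau\in T(U)$.

**Lemma 7 (Lifting Lemma).** *Let $T$ be a $b$-test over $\Omega$, let $2e^2\Delta M\le e^b$, and let $t>1$. There is a $(t-1)$-test $T'$ over $\Omega^M$ with the following property. If $P$ is $T'$-clean under $X$, then every connected $Q\subseteq P$ has a set of fewer than $t|Q|$ cells that meets all conflicts inside $Q$.*

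*Proof.* Put $X_U\in T'(U)$ if there are pairwise cell-disjoint conflicts inside $U$ with at least $t|U|$ cells in total. For a uniform table, disjoint patterns are conflicts independently, each with probability at most $e^{-b|\tau|}$. Let $\tau$ range over the patterns on connected subsets of $U$. A union bound over families of disjoint patterns bounds the density of $T'(U)$ by

$$e^{-t|U|}\prod_\tau\big(1+e^{-(b-1)|\tau|}\big)\le\exp\Big(-t|U|+|U|\sum_{s\ge1}(e^{2-b}\Delta M)^s\Big)\le e^{-(t-1)|U|}.$$

If $P$ is clean, the cells of a maximal disjoint family of conflicts inside $Q$ form the required set. ∎

This set is small only on average over the nodes. We next make it small at every node, at the cost of discarding a few nodes at random.

**Lemma 8 (Balancing Lemma).** *In the setting of Lemma 7, let $P$ be $T'$-clean under $X$. Let $J\ge2$ be an integer and put $L=J(\Delta+1)(2\Delta)^Jt$. There is a distribution on pairs $(Q,\Phi)$, with $Q\subseteq P$ and $\Phi\subseteq Q\times[M]$, such that*

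1. *$\Phi$ has at most $L$ cells at each node and meets every conflict inside $Q$, and*
2. *$\Pr[S\subseteq Q]\ge1-4/J$ for every clique $S\subseteq P$.*

*Proof.* Let $\alpha$ be a probability distribution on the cliques of $P$. By the minimax theorem, it suffices to find one pair with property 1 for which the cliques not contained in $Q$ have $\alpha$-weight at most $4/J$.

Using distances in $G[P]$, define

$$y_u=\sum_{S\ni u}\alpha_S,\qquad \hat y_v=\sum_{u\in P}y_u\,(2\Delta)^{-\operatorname{dist}(u,v)}.$$

Then $y_v\le\hat y_v$ and $\sum_v\hat y_v\le2\sum_uy_u\le2(\Delta+1)$. Discard the nodes with $\hat y_v=0$, which loses no weight. Give every other node the level $\lfloor\log_{2\Delta}\hat y_v\rfloor$. Adjacent nodes have $\hat y$-values within a factor $2\Delta$, so their levels differ by at most one.

A clique meets at most two levels. Hence, for some residue modulo $J$, deleting all nodes whose level has that residue loses weight at most $2/J$. Delete them. Within each remaining component $Q'$, the values $\hat y_v$ differ by a factor of at most $(2\Delta)^J$.

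In each $Q'$ take the set of cells given by Lemma 7, and delete the nodes that own more than $L$ of these cells. Fewer than $t|Q'|/L$ nodes of $Q'$ are deleted. Over all components, the weight lost in this step is at most

$$\sum_{v\text{ deleted}}\hat y_v\ \le\ \frac tL\,(2\Delta)^J\sum_v\hat y_v\ \le\ \frac2J.$$

Let $Q$ be the set of surviving nodes and $\Phi$ the set of their chosen cells. A conflict inside $Q$ is connected, so it lies in a single component $Q'$ and meets $\Phi$. ∎

### 2.4 A Universal Table

**Lemma 9.** *Let $T$ be a $b$-test over $\Omega$ with $b\ge4(q+1)^N$. There is a map $h:[N]\to\Omega$ such that, in every instance, $V$ is $T$-clean under $v\mapsto h(v)$.*

*Proof.* An instance is given by a subset of $[N]$, a set of edges, and a set of forbidden partial assignments. So there are at most $2^{2N+N^2+(q+1)^N}<e^b$ pairs consisting of an instance and a connected set. A uniformly random $h$ fails for a given pair with probability at most $e^{-b}$. ∎

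## 3 Algorithmic Preliminaries & Notation

Fix a real number $F\ge2$ and put $R=\max\{1,\lceil\log_Fn\rceil\}$.

**Definition 10 (Cover).** A *cover* is a finite list of weighted node sets, called *pieces*. Each piece is stored at a *center* and lies within distance $R$ of that center. Write $w(S)$ for the total weight of the pieces that contain $S$. The cover is a *$\gamma$-cover* if $w(\{v\})\le1$ for every node $v$ and $w(S)\ge\gamma$ for every clique $S$.

In $O(R)$ rounds, all centers can collect the data of their pieces and send answers back. Messages are unbounded, so overlaps between pieces cost nothing.

**Lemma 11.** *A $\frac1{2F^2}$-cover can be computed deterministically in $O(R)$ rounds.*

*Proof.* For $\operatorname{dist}(c,v)\le R$ let $\varphi_c(v)=F^{-\operatorname{dist}(c,v)}/Z_v$, where $Z_v$ is chosen so that $\sum_c\varphi_c(v)=1$. For larger distances let $\varphi_c(v)=0$. The pieces of center $c$ are the nonempty sets $\{v:\varphi_c(v)>\theta\}$ for $\theta>0$. Each has as its weight the length of the interval of values $\theta$ that produce it. Thus $w(S)=\sum_c\min_{v\in S}\varphi_c(v)$, and $w(\{v\})=1$.

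Let $S$ be a clique, fix $u\in S$, and put

$$Y=\sum_{c:\ \operatorname{dist}(c,u)<R}F^{-\operatorname{dist}(c,u)}\ \ge\ 1.$$

Every $v\in S$ satisfies $Z_v\le F(Y+nF^{-R})\le2FY$. So $\varphi_c(v)\ge F^{-\operatorname{dist}(c,u)}/(2F^2Y)$ whenever $\operatorname{dist}(c,u)<R$. Summing over these $c$ proves the claim. ∎

## 4 Deterministic LLL (Theorem 2)

**Parameters.** Let $C_0$ be a large absolute constant, and set

$$F=\Big(\frac{\lambda}{C_0\log\Delta}\Big)^{1/5},\qquad H=2\Delta F,\qquad\gamma_0=\frac1{4F^2}.$$

If $C$ is large enough in terms of $C_0$, then $F\ge2$ and $\log F=\Omega(\log(\lambda/\log\Delta))$. For the final choice of values we use

$$b_1=256\ln H,\qquad K=16F^2,\qquad M_0=\big\lceil K\,(b_1+\ln(\Delta+1)+1)\big\rceil.$$

We have $eKM_0=O(F^5\log\Delta)$, which is at most $\lambda$ when $C_0$ is large. So Lemma 6 gives a $b_1$-test $T_1$ over $\Omega_1=[q]^{M_0}$, and its bound $B$ satisfies

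$$B/M_0\le2/K<\gamma_0. \tag{2}$$

For $j\ge1$ set

$$J_j=2^{j+4},\qquad t_j=e^{b_j/2},\qquad M_j=\lfloor H^{3J_j}t_j\rfloor,\qquad b_{j+1}=t_j-1.$$

Since $b_{j+1}\ge2b_j$, induction gives $b_j\ge8J_j\ln H$. As $H\ge8$, it follows that

$$2e^2\Delta M_j\le H^{4J_j}t_j\le e^{b_j}.$$

So Lemma 7 lifts $T_j$ to a $b_{j+1}$-test $T_{j+1}$ over $\Omega_{j+1}=\Omega_j^{M_j}$.

Let $L_j$ be the bound of Lemma 8 for $J_j$ and $t_j$. We have

$$J_j^2(\Delta+1)^2F^2(2\Delta)^{J_j}t_j\le H^{2J_j+2}t_j\le M_j,$$

which rearranges to

$$(\Delta+1)\,\frac{L_j}{M_j}\le\frac{4}{J_j}\,\gamma_0. \tag{3}$$

Let $s$ be the first index with $b_s\ge4(q+1)^N$. We have $b_{j+1}/4\ge2^{b_j/4}$ and $\log^*b_1\ge\log^*(\Delta\lambda)-O(1)$. Hence $s=O(\ell)$.

**Algorithm.**

1. *(Initialize)* Compute the cover of Lemma 11. Each node $v$ takes the symbol $h(v)\in\Omega_s$, where $h$ is the first map that satisfies Lemma 9 for $T_s$. This map depends only on the global parameters.

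   **Runtime:** $O(R)$.

2. *(Shorten the lists)* For $j=s-1,\dots,1$, view the current symbols as a table $X\in(\Omega_j^{M_j})^V$ and do the following.
   - The center of each piece $P$ applies Lemma 8. It replaces $P$ by all pairs $(Q,\Phi)$ in the distribution, dividing the weight of $P$ among them according to their probabilities.
   - Each node $v$ computes, for each $i$, the total weight of the pairs with $(v,i)\in\Phi$. It picks an index $\sigma(v)$ that minimizes this weight and keeps only the content of that cell.
   - Each pair $(Q,\Phi)$ becomes the piece $\{v\in Q:(v,\sigma(v))\notin\Phi\}$, with the same weight and center.

   **Runtime:** $O(R)$ for each $j$.

3. *(Choose the values)* The symbols now form a table $X\in([q]^{M_0})^V$. The center of each piece $P$ computes the prices $\pi_P$ of Lemma 6. Let $w_P$ be the weight of $P$. Each node $v$ outputs the content of a cell $(v,i)$ that minimizes
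   $$\Pi(v,i)=\sum_{P\ni v}w_P\,\pi_P(v,i).$$

   **Runtime:** $O(R)$.

**Lemma 12.** *For $j=s,\dots,1$, when the symbols lie in $\Omega_j$, the current cover is a $\gamma_0$-cover and all its pieces are $T_j$-clean.*

*Proof.* After step 1 we have a $2\gamma_0$-cover, and its pieces are $T_s$-clean by Lemma 9. Consider iteration $j$ of step 2. Suppose it starts with a $\gamma$-cover by $T_{j+1}$-clean pieces, where $\gamma\ge\gamma_0$.

The new pieces are $T_j$-clean. Otherwise the selected cells of some connected subset of a new piece would form a conflict inside $Q$ that avoids $\Phi$.

The weight at a node does not increase, so it stays at most 1. Splitting the pieces leaves each clique $S$ with weight at least $(1-4/J_j)\gamma$. At a node $v$, the weights computed for the $M_j$ indices sum to at most $L_j$. So $v$ is removed from pieces of total weight at most $L_j/M_j$. Since $|S|\le\Delta+1$, inequality (3) shows that $S$ keeps weight at least $(1-8/J_j)\gamma$.

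Finally, $\sum_{j\ge1}8/J_j=1/2$. So the weight of a clique never drops below half of the initial bound $2\gamma_0$. ∎

*Proof of Theorem 2.* The algorithm takes $O(sR)$ rounds, which is the stated bound.

By Lemma 12, the prices in step 3 exist. They satisfy $\sum_i\Pi(v,i)\le B$ for each $v$. By (2), every selected cell $c$ therefore has $\Pi(c)<\gamma_0$.

Suppose the output contains a forbidden assignment on a clique $S$. Then the selected cells of $S$ form a violated pattern $\tau$. Every piece containing $S$ charges $\tau$ at least $|S|$. Thus

$$\sum_{c\in\tau}\Pi(c)\ge w(S)\,|S|\ge\gamma_0|S|,$$

a contradiction. ∎

## 5 Randomized LLL (Theorem 3)

The randomized algorithm fixes most variables in $O(1)$ rounds and applies Theorem 2 to the small components that remain. In this section we call a forbidden partial assignment an *atom*. We write $a\ni v$ if the partial assignment $a$ gives a value to $v$, and $|a|$ for the number of values it gives. Condition (1) then reads $\sum_{a\ni v}(\lambda/q)^{|a|}\le1$.

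### 5.1 Removing Heavy Partial Assignments

**Lemma 13.** *Put $\mu=\lambda/2^{k(k+1)}$. In $O(1)$ rounds the instance can be replaced by one of arity at most $k$ and slack $\mu$ whose solutions solve the original. In the new instance no atom properly contains another, and*

$$\sum_{a\supsetneq z}(\mu/q)^{|a|-|z|}\le1\qquad\text{for every nonempty partial assignment }z, \tag{4}$$

*where $a$ ranges over the atoms.*

*Proof.* For $j=k-1,\dots,1$, add as a new atom every $z$ of size $j$ that violates (4) for the current atoms. At the end, discard each atom that properly contains another atom. Whether $z$ is added depends only on atoms that contain $z$, and these are known to the nodes of $z$.

If $z$ is properly contained in a final atom, then $z$ was not added. So (4) held when $z$ was examined. Later steps add only atoms smaller than $z$ or of the same size, so (4) still holds at the end.

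An added $z$ satisfies $(\mu/q)^{|z|}\le\sum_{a\supsetneq z}(\mu/q)^{|a|}$, and an atom has at most $2^k$ subsets. So each step multiplies $\sum_{a\ni v}(\mu/q)^{|a|}$ by at most $1+2^k$. Initially this sum is at most $\mu/\lambda=2^{-k(k+1)}$, so at the end it is at most 1. ∎

### 5.2 Shattering

Let $m=\lfloor\sqrt\mu/2\rfloor$. Each node fills $m$ cells with independent uniform values. A *placement* of a partial assignment $z$ puts each value of $z$ in one cell of its node. We regard a placement as a set of cell–value pairs, and call it *realized* if the cells hold these values.

Let $A_v$ be the number of realized placements of atoms $a\ni v$. Let

$$Y_v=\sum_{a\ni v}\ \sum_{z\subseteq a,\ z\not\ni v}\#\{\text{realized placements of }z\}\cdot(m/q)^{|a|-|z|},$$

where the empty assignment has one realized placement. Call $v$ *bad* if $A_v\ge m$ or $Y_v\ge1$.

**Lemma 14.** *If $t$ is a positive integer and $m\ge2(kt+1)^k$, then $\Pr[v\text{ is bad}]\le2^{1-t}$.*

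*Proof.* Both $A_v$ and $mY_v$ have the form $Z=\sum_\tau c_\tau\mathbf 1[\tau\text{ is realized}]$, with $c_\tau\ge0$ and $|\tau|\le k$. For a set $\rho$ of cell–value pairs, put

$$D(\rho)=\sum_{\tau\supseteq\rho}c_\tau\,q^{-|\tau\setminus\rho|}.$$

We claim that $D(\rho)\le1$. We may assume that $\rho$ is a placement of some $z$, since otherwise the sum is empty.

- For $A_v$ we have $D(\rho)=\sum_{a\supseteq z,\,a\ni v}(m/q)^{|a|-|z|}$. If $z$ is an atom, this sum has at most one term, which equals 1. Otherwise it is at most $m/\mu$, by (4) or, for empty $z$, by the slack condition.
- For $mY_v$ the same two bounds give $D(\rho)\le m\sum_{a\supsetneq z,\,a\ni v}(2m/q)^{|a|-|z|}\le2m^2/\mu\le1$.

Now condition on the contents of at most $kt$ cells. The conditional expectation of $Z$ is at most the sum of $D(\rho)$ over the subsets $\rho$ of at most $k$ of the fixed pairs. This is at most $(kt+1)^k$. Expanding $Z^t$ one factor at a time gives $\mathbb EZ^t\le(kt+1)^{kt}$. By Markov's inequality, $\Pr[Z\ge m]\le2^{-t}$. ∎

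**Algorithm.**

1. *(Sample)* Apply Lemma 13 and fill the cells. Let $U$ consist of the bad nodes and their neighbors.
2. *(Fix most variables)* Each $v\notin U$ has $A_v<m$, so one of its cells lies in no realized placement of an atom. It outputs the content of such a cell.
3. *(Solve the small components)* Substitute the fixed values, and apply Theorem 2 to each component of $G[U]$.

*Proof of Theorem 3.* By step 2, no atom that lies entirely outside $U$ occurs.

The remaining instance has slack $m$. If $v\in U$ is bad, none of its neighbors is fixed, and (1) holds at $v$ because $m\le\mu$. If $v\in U$ is not bad, the left side of (1) is at most $Y_v<1$.

Choose $t=O(\log\Delta)$ so that $(\Delta+1)2^{1-t}\le1/(2e\Delta^6)$. For $C_k$ large, Lemma 14 applies. Thus each node lies in $U$ with probability at most $1/(2e\Delta^6)$. This event depends only on the cells within distance 2 of the node.

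Suppose a component of $G[U]$ has more than $\Delta^5r$ nodes. Choosing greedily, we find $r$ of its nodes that have pairwise distance at least 5 and are connected in $G^5$. There are at most $n(e\Delta^6)^r$ such sets, and the members of each lie in $U$ independently. So such a component exists with probability at most $n2^{-r}$. Taking $r=O(\log n)$, all components have at most $n'=O(\Delta^5\log n)$ nodes with high probability.

For $C_k$ large we also have $m\ge C^2\log^2\Delta$. Hence $m/\log\Delta\ge\sqrt m$ and $\log(m/\log\Delta)=\Omega(\log\lambda)$. Theorem 2, with size bound $n'$ and slack $m$, gives the stated running time. ∎

## 6 Consequences (Theorem 1 and Corollary 4)

First we reduce to uniform variables. Suppose a variable takes at most $q$ values, with probabilities $P(a)$. Since $\sum_a\lfloor4qP(a)\rfloor\ge3q$, there are nonnegative integers $n_a\le4qP(a)$ with sum $2q$. Replace the variable by a uniform one on $[2q]$ in which $n_a$ symbols stand for $a$. No probability more than doubles, so the slack at most halves.

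*Proof of Theorem 1.* Join two variables if some event depends on both. The resulting graph has at most $kn$ nodes and degree at most $\Delta=k(d+1)$. The dependency graph can simulate it with constant overhead.

Each variable occurs in at most $d+1$ events, so (1) holds with $\lambda=(d^\varepsilon/2)^{1/k}$. For $d\ge d_0$, half of this value meets the hypotheses of Theorems 2 and 3, and $\log(\lambda/\log\Delta)=\Theta(\log d)$. This gives both upper bounds.

For the lower bounds, take a $\delta$-regular graph and let each node choose one of its edges. For each edge, the bad event is that both endpoints choose it. The arity is 2, $p=\delta^{-2}$ and $d\le2\delta$. So $pd^{1+\varepsilon}\le1$ when $\varepsilon<1$ and $\delta$ is large. Orienting each chosen edge away from the node that chose it gives a sinkless orientation. The lower bounds of [BFH+16, CKP16] therefore apply. ∎

*Proof of Corollary 4.*

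1. At each node $\sum_Sp_S\le D/q$, so the slack is $\Delta^{\varepsilon/2}$. Apply Theorem 2.

2. Work in $G^2$. Forbid every event in which a node and $f$ specified neighbors all get the same color. The left side of (1) is at most
$$(\Delta+1)\binom\Delta f c^{-f}\lambda^{f+1}\le(\Delta+1)\,\lambda\Big(\frac{e\Delta\lambda}{fc}\Big)^f.$$
For $\lambda=2C\log\Delta$ and a suitable $f=O((\Delta/c)\log\Delta)$, this is at most 1. Apply Theorem 2.

3. Assign each variable to one event that uses it, and merge the variables assigned to the same event. Now each event has at most $d+1$ variables, and each variable occurs in at most $d+1$ events. So $\Delta\le d^2$ and the slack is $d^{\Omega(\varepsilon)}$. For $d\ge\log^{1/3}n$, apply Theorem 2. For smaller $d$, use the deterministic $O(d^2+\log^*n)$-round algorithm of [BGR20] for the criterion $p<2^{-d}$. ∎

## 7 Conclusion

For constraints of bounded arity, the sinkless orientation lower bounds give the true complexity of the distributed LLL as soon as $d\ge\log^{(j)}n$ for a fixed $j$.

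Two gaps separate this from the Chang–Pettie conjecture. The first is the slack $C\log\Delta$ per variable, which pays for union bounds over connected sets and their orderings. The second is the number of stages, which is $\Theta(\log^*n)$ for constant degree, with each stage communicating across whole pieces. We do not know whether either loss is necessary.
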